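\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
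\newtheorem{rema}[prop]{Remark}

\begin{document}

\title[Special holonomy under collapse]{Special holonomy under collapse and parallel tensor fields on Einstein limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider limits of Riemannian manifolds with Ricci curvature at least $K$, with no bound on their sectional curvatures, volumes or dimensions. We prove that wherever the limit is a smooth Einstein manifold with constant $K$, its holonomy algebra is asymptotically contained in the holonomy algebras of the sequence. As an application we determine the closed Einstein manifolds which are Gromov--Hausdorff limits of K\"ahler manifolds with the same lower Ricci bound. We also show that a Ricci-flat metric of generic holonomy is never a limit of Ricci-flat manifolds of special holonomy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

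Let $(X_j,g_j,x_j)$ be a sequence of pointed, complete, connected Riemannian manifolds such that
\[\Ric (g_j)\ge K_j\, g_j,\qquad K_j\to K\in\R,\]
and let $m_j$ be a positive constant multiple of the volume measure of $X_j$. The dimension of $X_j$ is allowed to tend to infinity. We assume that the sequence converges, in the pointed measured Gromov--Hausdorff sense, to a proper metric measure space $(Z,d,m,x)$ with $\Supp m=Z$.

By an \emph{Einstein region} of $Z$ we mean a connected open subset $B$ which is a smooth manifold, on which $d$ is locally the distance of a smooth Riemannian metric $g$, and on which $m=e^{-f}\vol_g$ for a smooth function $f$ satisfying
\[\Ric(g)+\Hess f=K g.\leqno{(\mathrm E)}\]
The main case is that of an Einstein metric and a constant function $f$. Nothing is assumed about $Z\setminus B$. Typical examples are the regular parts of singular K\"ahler--Einstein spaces, such as the metrics with cone singularities which are smoothed in \cite{CDS}. Collapsed examples include the Calabi--Yau threefolds which arise as limits of $G_2$-manifolds in \cite{FHN}.

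Campana, Guenancia and P\u aun \cite{CGP} construct K\"ahler--Einstein metrics with cone singularities, and they use the Bochner formula on the regular part to show that holomorphic tensors vanish or are parallel. There the complex structure is given in advance. We ask here whether it can be lost in a degeneration: if the $X_j$ are K\"ahler, or more generally have special holonomy, must the same hold for $B$? When the sequence collapses this is far from clear, since a complex structure may exchange a direction which survives with one which disappears.

The question also bears on a classical problem. All known closed Ricci-flat manifolds have special holonomy. They exist in every large dimension and they collapse in many ways, so one could hope to find a Ricci-flat metric of generic holonomy among their limits. We will see that this is impossible.

\medskip

We identify $\so(V)$ with $\Lambda^2V$ for a Euclidean space $V$, and $V$ with its dual. The Lie algebra of the holonomy group of $X$ at $y$ is denoted by $\hol_y(X)\subset\Lambda^2T_yX$. A sequence of tensors $A_j$ of fixed order $r$ is called \emph{bounded} if $|A_j(v_1,\dots,v_r)|\le C$ for all unit vectors $v_i$, with $C$ independent of $j$. For instance, K\"ahler forms are bounded, whatever the dimensions. Our main result is the following.

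\begin{thma}[Main Theorem]
Let $B$ be an Einstein region and let $b\in B$. There are points $y_j\in X_j$ converging to $b$ and, for $j$ large, linear isometric embeddings $\iota_j:T_bB\to T_{y_j}X_j$ such that
\[\dist\big(\iota_j(\xi),\,\hol_{y_j}(X_j)\big)\longrightarrow 0\qquad\text{for every }\xi\in\hol_b(B).\]
Suppose moreover that we are given finitely many bounded sequences of parallel tensors on the $X_j$. Along a subsequence, $y_j$ and $\iota_j$ can be chosen so that for each of these sequences $(A_j)$ we have $\iota_j^*A_j\to A(b)$, where $A$ is a parallel tensor on $B$.
\end{thma}

Let $N\subset TB$ be the parallel subbundle spanned by the images of the elements of $\hol(B)$. It is the orthogonal complement of the flat factor in the local de Rham decomposition. If $f$ is constant and $K\ne0$, then $N=TB$.

\begin{thmb}\leavevmode
\begin{enumerate}
\item[$(i)$] If the $X_j$ are K\"ahler (resp.\ hyperk\"ahler), then on every Einstein region the bundle $N$ carries a parallel orthogonal complex structure (resp.\ a parallel hyperk\"ahler structure).
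\item[$(ii)$] Let $(B,g)$ be a closed connected manifold with $\Ric(g)=Kg$. Then $B$ is a Gromov--Hausdorff limit of compact K\"ahler manifolds of arbitrary dimensions with $\Ric\ge K_j\to K$ if and only if $N$ carries a parallel orthogonal complex structure.
\end{enumerate}
\end{thmb}

No convergence of measures is assumed in $(ii)$. For $K\neq0$ the condition in $(ii)$ says that $g$ is K\"ahler--Einstein. For $K=0$ we find in particular that a closed manifold with holonomy $G_2$ or $\mathrm{Spin}(7)$ lies at positive Gromov--Hausdorff distance from the set of all compact Ricci-flat K\"ahler manifolds.

We say that a subalgebra $\h\subset\so(V)$ has a \emph{generic factor} if there is an $\h$-invariant subspace $W\subset V$ with $\dim W\ge3$ and $\so(W)\subset\h$. A connected manifold has a generic factor if its holonomy algebra has one. Manifolds which are locally products of K\"ahler, $G_2$ and $\mathrm{Spin}(7)$ manifolds have none.

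\begin{thmc}\leavevmode
\begin{enumerate}
\item[$(i)$] If an Einstein region $B$ has a generic factor, then so does $X_j$ for all large $j$. In particular, if $K=0$, $f$ is constant and the $X_j$ have no generic factor, then every non-flat irreducible local factor of $B$ has holonomy algebra $\mathfrak{su}(p)$, $\mathfrak{sp}(p)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$.
\item[$(ii)$] Let $(B,g)$ be a closed connected manifold with $\Ric(g)=Kg$ which has a generic factor. There is $\delta>0$ such that every closed connected manifold $X$, of any dimension, with $\Ric\ge K-\delta$ and $d_{GH}(X,B)\le\delta$ has a generic factor.
\item[$(iii)$] For every $n\ge4$ there is a metric of positive Ricci curvature on $S^2\times S^{n-2}$ which, with its normalized volume measure, is not a measured Gromov--Hausdorff limit of closed manifolds without generic factor satisfying $\Ric\ge K_j\to0$.
\end{enumerate}
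\end{thmc}

Several related results are known. For metrics on a fixed manifold converging in $C^1$, the semicontinuity of holonomy is proved by G\"otzfried \cite{Go}. The persistence of special holonomy under smooth Ricci-flat deformations is studied in \cite{DWW} and \cite{AKWW}. The closest earlier work is that of Honda, in fixed dimension. He proves the weak convergence of Hessians under a lower Ricci bound \cite{Ho1}. For non-collapsed sequences with bounded Ricci curvature he proves their strong convergence, and uses it to pass to the limit in the curvature tensor \cite{Ho2}. He also shows that the complex structures of compact K\"ahler manifolds converge strongly exactly when there is no collapse, and that the limit is then K\"ahler in a weak sense \cite{Ho3}. Stability results without a dimension bound are due to Gigli--Mondino--Savar\'e \cite{GMS} and Ambrosio--Honda \cite{AH}, and a distributional curvature tensor is defined by Gigli \cite{Gi}. Sections \ref{sec:lift} and \ref{sec:boch} follow the methods of these papers. To our knowledge, the conclusions of Theorems A, B and C for collapsing sequences do not appear in them or elsewhere in the literature.

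\medskip

Here is an outline of the proof of Theorem A. No fibration of $X_j$ over $B$ is available, so we compare the two spaces through their functions.
\begin{itemize}
\item With the resolvent of the Laplacian we lift test functions from $B$ to $X_j$, and then tensors.
\item By $(\mathrm E)$, the Bochner inequality for these lifts becomes an equality in the limit. It follows that lifting commutes asymptotically with covariant differentiation. In particular, parallel tensors have parallel limits.
\item Let $Q_j$ be the projection of $\Lambda^2TX_j$ onto the orthogonal complement of the holonomy algebra. It annihilates the curvature of $X_j$, and we must pass to the limit in this relation. The difficulty is that $Q_j$ applied to a lifted form has components in the collapsing directions, where we know nothing about the curvature. We integrate by parts, and we control these components using Chern's observation \cite{Ch} that a parallel endomorphism commutes with the Hodge Laplacian. The resulting estimate does not involve the dimension.
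\end{itemize}
Theorems B and C require two further arguments. The first shows that volume cannot concentrate on a proper subset of a closed smooth limit, even when the dimension is unbounded (Section \ref{sec:meas}). The second is a gap lemma for subalgebras of $\so(V)$, uniform in $\dim V$ (Section \ref{sec:gen}).

\section{Test functions along the sequence}\label{sec:lift}

We embed all the $X_j$ and $Z$ isometrically in a complete separable metric space $\cX$ realizing the convergence. Thus $x_j\to x$, bounded parts of $X_j$ and of $Z$ are asymptotically close to each other, and $m_j\to m$ against the space $C_{bs}(\cX)$ of bounded continuous functions with bounded support. Integrals and $L^p$ norms are taken with respect to $m_j$ on $X_j$ and with respect to $m$ on $Z$. Pointwise norms of tensors are Hilbert--Schmidt norms, and $C$ denotes a constant independent of $j$. We fix $k\ge0$ with $K_j\ge-k$ for all $j$, and an Einstein region $B$. On $B$ we write $\Delta_f=\Delta-\la\nabla f,\nabla\,\cdot\,\ra$ and $\dv_f=\dv-df$.

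\subsection{Convergence of functions}
Let $a_j$ be uniformly bounded functions on $X_j$, supported in a fixed bounded subset of $\cX$. We write $a_j\to a$ if
\[\int\varphi\, a_j\to\int\varphi\, a\quad\text{for all }\varphi\in C_{bs}(\cX),\qquad\text{and}\qquad\int a_j^2\to\int a^2 .\]
Equivalently, $\|a_j-\varphi\|_{L^2}\to\|a-\varphi\|_{L^2}$ for all $\varphi\in C_{bs}(\cX)$. Approximating the limits in $L^2$ by such functions $\varphi$, one sees that this convergence is compatible with sums and products.

The heat semigroup $P_t$ of $X_j$ satisfies the dimension-free estimates of Bakry--\'Emery and Bakry--Ledoux, see \cite{BGL}:
\begin{equation}\label{eq:heat}
|\nabla P_ta|\le e^{kt}\sup|\nabla a|\quad(t>0),\qquad |\nabla P_ta|\le \frac{C(k)}{\sqrt t}\sup|a|\quad(0<t\le1).
\end{equation}

\begin{lemm}\label{lem:comp}
If the $a_j$ are uniformly bounded, are supported in a fixed bounded set and satisfy $\int|\nabla a_j|^2\le C$, then a subsequence converges.
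\end{lemm}

\begin{proof}
Choose $\varphi\in C_{bs}(\cX)$ with $0\le\varphi\le1$ and $\varphi=1$ on all the supports. By \eqref{eq:heat} and the Arzel\`a--Ascoli theorem, along a subsequence $\varphi P_ta_j$ converges uniformly for every rational $t\in(0,1]$. The spectral theorem gives
\[\|a_j-\varphi P_ta_j\|_{L^2}^2\le\|a_j-P_ta_j\|^2_{L^2}\le t\int|\nabla a_j|^2\le Ct.\]
Hence the uniform limits converge in $L^2(m)$ to some function $a$ as $t\to0$, and $a_j\to a$.
\end{proof}

\subsection{Lifts and cut-off}

\begin{defi}
A \emph{lift} of $u\in C_c^\infty(B)$ is a sequence $u_j\in C_c^\infty(X_j)$, supported in a fixed bounded set, such that
\[|u_j|+|\nabla u_j|+|\Delta u_j|\le C,\qquad u_j\to u,\qquad\Delta u_j\to\Delta_fu.\]
Here $u$ and $\Delta_fu$ are extended by zero to $Z$.
\end{defi}

We use the following results of \cite{GMS}, which hold with no bound on the dimensions. The space $Z$ is an $\mathrm{RCD}(-k,\infty)$ space. If $v_j\to v$ strongly in $L^2$, then the heat flows of $v_j$ on $X_j$ converge strongly in $L^2$ to the heat flow of $v$ on $Z$. The same therefore holds for the resolvents.

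\begin{lemm}\label{lem:lift}
Every $u\in C_c^\infty(B)$ has a lift.
\end{lemm}

\begin{proof}
Put $\lambda=k+1$ and $v=\lambda u-\Delta_fu$. The Cheeger energy of $Z$ is local, so $u$ belongs to the domain of the Laplacian $\Delta_Z$, with $\Delta_Zu=\Delta_fu$. Thus $u=(\lambda-\Delta_Z)^{-1}v$.

Extend $v$ to a Lipschitz function with bounded support on $\cX$. Restricting it to $X_j$ and smoothing, we obtain uniformly Lipschitz functions $v_j\in C_c^\infty(X_j)$, supported in a fixed bounded set, which converge uniformly to $v$. Set
\[w_j=(\lambda-\Delta)^{-1}v_j=\int_0^\infty e^{-\lambda t}P_tv_j\,dt.\]
These functions are smooth and uniformly bounded. So are the functions $\Delta w_j=\lambda w_j-v_j$, and $|\nabla w_j|\le C$ by \eqref{eq:heat}. By \cite{GMS}, $w_j$ converges to $u$ in $L^2$. As the $w_j$ are uniformly Lipschitz and $m$ has full support, the convergence is uniform on bounded sets. Hence $\Delta w_j$ converges to $\Delta_fu$ uniformly on bounded sets as well.

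It remains to cut off. Take $u'\in C_c^\infty(B)$ equal to $1$ on $\Supp u$, with support in the ball $B(x,R-1)$ for some $R$, and let $w_j'$ be the functions associated with $u'$ as above. Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Define $\chi_j=\theta(w_j')$ on $B(x_j,R+1)$ and $\chi_j=0$ elsewhere. For $j$ large, $\chi_j$ is smooth and compactly supported, it satisfies $|\nabla\chi_j|+|\Delta\chi_j|\le C$, and it equals $1$ on a fixed neighborhood of $\Supp u$ in $\cX$.

We claim that $u_j=\chi_jw_j$ is a lift. Choose a Lipschitz function $\varphi\in C_{bs}(\cX)$ which vanishes near $\Supp u$ and equals $1$ on $\Supp\nabla\chi_j$ for all large $j$. Then $w_j\to0$ uniformly on $\Supp\varphi$, so that
\[\int\varphi^2|\nabla w_j|^2=-\int w_j\big(\varphi^2\Delta w_j+2\varphi\la\nabla\varphi,\nabla w_j\ra\big)\longrightarrow0.\]
In the expression $\Delta u_j=\chi_j\Delta w_j+w_j\Delta\chi_j+2\la\nabla\chi_j,\nabla w_j\ra$, the first term converges to $\Delta_fu$ and the other two tend to zero in $L^2$. The other requirements are clear.
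\end{proof}

\begin{lemm}\label{lem:gamma}
If $u_j$ and $v_j$ are lifts of $u$ and $v$, then $\int|\Hess u_j|^2\le C$ and $\la\nabla u_j,\nabla v_j\ra\to\la\nabla u,\nabla v\ra$.
\end{lemm}

\begin{proof}
The integrated Bochner formula gives
\begin{equation}\label{eq:boch}
\int|\Hess u_j|^2\le\int(\Delta u_j)^2-K_j\int|\nabla u_j|^2\le C.
\end{equation}
A sum of lifts is a lift, so by polarization we may assume $v_j=u_j$. By \eqref{eq:boch}, Lemma \ref{lem:comp} applies to $|\nabla u_j|^2$. Let $a\ge0$ be the limit of a subsequence. If $w_j$ is a lift of $w\in C_c^\infty(B)$, then
\[\int w_j|\nabla u_j|^2=\int\Big(\tfrac12u_j^2\,\Delta w_j-w_ju_j\,\Delta u_j\Big)\longrightarrow\int\Big(\tfrac12u^2\Delta_fw-wu\,\Delta_fu\Big)=\int w|\nabla u|^2.\]
So $a=|\nabla u|^2$ on $B$. Moreover $\int a=-\lim\int u_j\Delta u_j=\int|\nabla u|^2$, which forces $a=0$ outside $B$.
\end{proof}

\section{The equality case in the Bochner formula}\label{sec:boch}

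A \emph{test tensor} is a smooth, compactly supported covariant tensor on $B$. It can be written as a finite sum of terms
\[u^0\,du^1\otimes\dots\otimes du^r,\qquad u^i\in C^\infty_c(B),\]
where we allow the factor $u^0$ to be absent. Replacing each function by a lift, we obtain a sequence of tensors $T_j$ on $X_j$, which we call a \emph{lift} of the test tensor $T$. For differential forms we use wedge products, so that the lifts are forms and the exterior derivative of a lift of $\eta$ is a lift of $d\eta$.

Lifts are uniformly bounded, and Lemma \ref{lem:gamma} gives
\begin{equation}\label{eq:scal}
\la T_j,S_j\ra\to\la T,S\ra .
\end{equation}
In particular, two lifts of the same tensor differ by a term which tends to zero in $L^2$. For an arbitrary sequence of tensors $E_j$ on $X_j$ we may therefore write
\[E_j\approx T\qquad\text{if}\qquad\|E_j-T_j\|_{L^2}\to0\]
for one, or equivalently any, lift $T_j$ of $T$. Tensor products of lifts are lifts. By Lemma \ref{lem:gamma}, a contraction of a lift of $T$ is $\approx$ the same contraction of $T$.

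The next statement is the only place in the proof of Theorem A where $(\mathrm E)$ is used.

\begin{prop}\label{prop:hess}
If $T_j$ is a lift of a test tensor $T$, then $\nabla T_j\approx\nabla T$.
\end{prop}

\begin{proof}
By the Leibniz rule it is enough to prove that $\Hess u_j\approx\Hess u$ for a lift of a function $u$. Write $\Gamma(u,v)=\la\nabla u,\nabla v\ra$. We have the identities
\begin{gather*}
2\Hess u(\nabla v,\nabla w)=\Gamma(v,\Gamma(u,w))+\Gamma(w,\Gamma(u,v))-\Gamma(u,\Gamma(v,w)),\\
\int a\,\Gamma(v,\Gamma(u,w))=-\int\Gamma(u,w)\big(a\,\Delta v+\Gamma(a,v)\big).
\end{gather*}
They hold for compactly supported functions on $X_j$, and also on $B$ with $\Delta_f$ in place of $\Delta$. By Lemma \ref{lem:gamma} we can pass to the limit in the last integral. This shows that
\[\int\la\Hess u_j,S_j\ra\to\int\la\Hess u,S\ra\]
for every lift $S_j$ of a test tensor $S$ of order two.

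On the other hand, \eqref{eq:boch} and the weighted Bochner formula on $B$ give
\begin{align*}
\limsup\int|\Hess u_j|^2&\le\int(\Delta_fu)^2-K\int|\nabla u|^2\\
&=\int|\Hess u|^2+\int(\Ric+\Hess f-Kg)(\nabla u,\nabla u),
\end{align*}
and the last integral vanishes by $(\mathrm E)$. Take $S=\Hess u$ and expand $\|\Hess u_j-S_j\|^2_{L^2}$. The two previous displays and \eqref{eq:scal} show that it tends to zero.
\end{proof}

\section{Parallel tensors and the curvature}\label{sec:par}

\subsection{Limits of parallel tensors}
We regard the tensors $A_j$ below as contravariant, and we write $A_j(T_j)$ for the full contraction.

\begin{prop}\label{prop:par}
Let $A_j$ be a bounded sequence of parallel tensors of order $r$ on the $X_j$. Along a subsequence, there is a parallel tensor $A$ on $B$ such that $A_j(T_j)\to A(T)$ for every lift of every test tensor $T$ of order $r$.
\end{prop}

\begin{proof}
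We start with a remark. If a tensor $E$ is a sum of at most $p$ decomposable tensors, then it lies in $\otimes^rW$ for a subspace $W$ of dimension at most $pr$. Expanding in an orthonormal basis of $W$ we get
\begin{equation}\label{eq:rank}
|A_j(E)|\le C(pr)^{r/2}|E|.
\end{equation}
In particular, the convergence of $A_j(T_j)$ and the value of the limit do not depend on the lift of $T$.

Cover $B$ by countably many charts $U$ whose coordinates $z^1,\dots,z^n$ extend to elements of $C_c^\infty(B)$, and choose lifts of them. The functions $A_j(dz_j^{i_1},\dots,dz_j^{i_r})$ are uniformly bounded. As $A_j$ is parallel, their gradients are bounded by $C\sum_i|\Hess z_j^i|$. By Lemmas \ref{lem:comp} and \ref{lem:gamma} and a diagonal argument, they all converge along a subsequence, to bounded functions $A^{i_1\dots i_r}$. If $T=\sum T_{i_1\dots i_r}dz^{i_1}\otimes\dots\otimes dz^{i_r}$ is supported in $U$, then $A_j(T_j)\to\sum T_{i_1\dots i_r}A^{i_1\dots i_r}$. This limit does not depend on the chart. We thus obtain a locally bounded measurable tensor $A$ on $B$ such that $A_j(T_j)\to A(T)$ for all $T$.

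Let now $V=w\nabla v$ with $v,w\in C_c^\infty(B)$, and put $V_j=w_j\nabla v_j$. Then $\dv V_j\to\dv_fV$. Since $A_j$ is parallel,
\[\int A_j(\nabla_{V_j}T_j)=-\int A_j(T_j)\,\dv V_j .\]
By Proposition \ref{prop:hess} we have $\nabla_{V_j}T_j\approx\nabla_VT$. This tensor is a sum of a bounded number of decomposable ones, so \eqref{eq:rank} allows us to replace it by a lift of $\nabla_VT$. In the limit we get
\[\int A(\nabla_VT)=-\int A(T)\,\dv_fV.\]
This means that $\nabla A=0$ in the sense of distributions. Therefore $A$ is smooth and parallel.
\end{proof}

\subsection{Passing to the limit in the curvature}
For two functions $v,w$ on a Riemannian manifold we consider the following $1$-form and $2$-forms:
\begin{gather*}
\gamma(a)=\la\nabla_adv,dw\ra,\qquad\rho(a,a')=\la R(a,a')\nabla v,\nabla w\ra,\\
\sigma(a,a')=\la\nabla_adv,\nabla_{a'}dw\ra-\la\nabla_{a'}dv,\nabla_adw\ra .
\end{gather*}
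Here $R(a,a')=[\nabla_a,\nabla_{a'}]-\nabla_{[a,a']}$. Differentiating $\gamma$ gives
\begin{equation}\label{eq:struct}
\rho=d\gamma+\sigma .
\end{equation}
By the pair symmetry of $R$, the form $\rho$ is the curvature endomorphism $R(\nabla v,\nabla w)$. It takes its values in the holonomy algebra.

Let $Q_j$ be the orthogonal projection of $\Lambda^2TX_j$ onto any parallel subbundle. Viewed as tensors of order four, the $Q_j$ form a bounded sequence of parallel tensors. By Proposition \ref{prop:par}, along a subsequence there is a parallel symmetric endomorphism $Q$ of $\Lambda^2TB$ such that
\begin{equation}\label{eq:Q}
\la Q_j\eta_j,\zeta_j\ra\to\la Q\eta,\zeta\ra
\end{equation}
for all lifts of test $2$-forms $\eta,\zeta$. We point out that $Q$ need not be a projection, and that in general we do not have $Q_j\eta_j\approx Q\eta$. The following holds nevertheless.

\begin{prop}\label{prop:curv}
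Let $\rho$ be the form associated with $v,w\in C_c^\infty(B)$, and let $\rho_j$ be the form on $X_j$ associated with lifts $v_j,w_j$. For every lift $\eta_j$ of a test $2$-form $\eta$ we have
\[\int\la Q_j\eta_j,\rho_j\ra\longrightarrow\int\la Q\eta,\rho\ra .\]
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:chern}
\|d^*(Q_j\eta_j)\|_{L^2}\le C.
\end{equation}
The Hodge Laplacian $\Delta_H$ of $X_j$ is the sum of $\nabla^*\nabla$ and of a curvature term. Up to a constant factor, this term is $\sum_\alpha\xi_\alpha\cdot R(\xi_\alpha)\,\cdot\,$, where $(\xi_\alpha)$ is an orthonormal basis of $\hol(X_j)$ and the dot is the action of this algebra on forms. Being parallel, $Q_j$ commutes with $\nabla^*\nabla$ and with the action of $\hol(X_j)$. It therefore commutes with $\Delta_H$, cf.\ \cite{Ch}. As $\Delta_H$ is non-negative,
\begin{align*}
\|d^*(Q_j\eta_j)\|_{L^2}^2&\le\int\la\Delta_HQ_j\eta_j,Q_j\eta_j\ra+\int\la\Delta_H(1-Q_j)\eta_j,(1-Q_j)\eta_j\ra\\
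&=\int\la\Delta_H\eta_j,\eta_j\ra=\|d\eta_j\|^2_{L^2}+\|d^*\eta_j\|_{L^2}^2 .
\end{align*}
The form $d\eta_j$ is a lift, so it is bounded. For $d^*\eta_j$ we use the formula
\begin{align*}
-d^*(u^0du^1\wedge du^2)={}&i_{\nabla u^0}(du^1\wedge du^2)\\
&+u^0\big(\Delta u^1\,du^2-\Delta u^2\,du^1+\nabla_{\nabla u^1}du^2-\nabla_{\nabla u^2}du^1\big).
\end{align*}
Together with Lemma \ref{lem:gamma}, it shows that $d^*\eta_j$ is bounded in $L^2$. This proves \eqref{eq:chern}.

Let $\gamma_j,\sigma_j$ be the forms associated with $v_j,w_j$, and let $\tilde\gamma_j,\tilde\sigma_j$ be lifts of the test forms $\gamma,\sigma$. The form $\gamma_j$ is the contraction of $\Hess v_j$ with the bounded vector field $\nabla w_j$. The form $\sigma_j$ is the commutator of $\Hess v_j$ and $\Hess w_j$. Proposition \ref{prop:hess} therefore gives
\[\|\gamma_j-\tilde\gamma_j\|_{L^2}\to0,\qquad\|\sigma_j-\tilde\sigma_j\|_{L^1}\to0.\]
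Using \eqref{eq:struct}, \eqref{eq:chern} and the bound $|Q_j\eta_j|\le C$, we obtain
\begin{align*}
\int\la Q_j\eta_j,\rho_j\ra&=\int\la d^*(Q_j\eta_j),\gamma_j\ra+\int\la Q_j\eta_j,\sigma_j\ra\\
&=\int\la d^*(Q_j\eta_j),\tilde\gamma_j\ra+\int\la Q_j\eta_j,\tilde\sigma_j\ra+o(1)\\
&=\int\la Q_j\eta_j,\,d\tilde\gamma_j+\tilde\sigma_j\ra+o(1).
\end{align*}
Finally, $d\tilde\gamma_j+\tilde\sigma_j$ is a lift of $d\gamma+\sigma=\rho$, and we conclude by \eqref{eq:Q}.
\end{proof}

\begin{rema}\label{rem:stab}
With $Q_j=\mathrm{Id}$, the proposition says that the curvature tensors converge when integrated against lifts. Together with Proposition \ref{prop:hess}, this gives
\[\int\big(|\nabla h_j|^2-2\la\mathring Rh_j,h_j\ra\big)\longrightarrow\int\big(|\nabla h|^2-2\la\mathring Rh,h\ra\big)\]
for symmetric lifts of a symmetric test $2$-tensor $h$. So if the $X_j$ are Ricci-flat and linearly stable, in the sense that this quadratic form is non-negative on all compactly supported symmetric $2$-tensors, then every Einstein region of the limit has the same property.
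\end{rema}

\section{From integral to pointwise convergence: proof of the Main Theorem}

We now take for $Q_j$ the projection onto the orthogonal complement of $\hol(X_j)$. Then $Q_j\rho_j=0$. Let $Q$ be the limit of a subsequence. By Proposition \ref{prop:curv}, $\int\la\eta,Q\rho\ra=0$ for all $\eta$, $v$ and $w$. Hence $Q$ annihilates every curvature endomorphism of $B$. The kernel of $Q$ is a parallel subbundle, so the Ambrose--Singer theorem gives
\[\hol(B)\subset\ker Q.\]
If $\eta$ is a test form with values in $\hol(B)$, it follows from \eqref{eq:Q} that
\begin{equation}\label{eq:int}
\int|Q_j\eta_j|^2=\int\la Q_j\eta_j,\eta_j\ra\longrightarrow0.
\end{equation}
Every subsequence has a further subsequence along which \eqref{eq:int} holds. It therefore holds for the whole sequence.

Let $e^1,\dots,e^n$ be an orthonormal coframe on a small ball around $b$, obtained by parallel transport along the geodesics issued from $b$. In this coframe, the bundle $\hol(B)$ and all parallel tensors have constant coefficients. Let $\varphi$ be a smooth function with compact support in the ball and equal to $1$ near $b$, and let $\alpha_j^p$ be a lift of $\varphi e^p$. If $\xi=\sum\xi_{pq}\,e^p\wedge e^q$ belongs to $\hol_b(B)$, then
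\[\xi_j:=\sum\xi_{pq}\,\alpha_j^p\wedge\alpha_j^q\]
is a lift of a test form with values in $\hol(B)$. Consider the function
\[\Phi_j=\sum_{p,q}\big|\la\alpha_j^p,\alpha_j^q\ra-\delta^{pq}\big|^2+\sum_\xi|Q_j\xi_j|^2,\]
where $\xi$ runs over a basis of $\hol_b(B)$.

For every small $s>0$, the integral of $\Phi_j$ over $X_j\cap B(b,s)$ tends to zero, by \eqref{eq:scal} and \eqref{eq:int}. The measure of this set is bounded below for $j$ large. A diagonal argument gives points $y_j\to b$ with $\Phi_j(y_j)\to0$. We orthonormalize $\alpha_j^1(y_j),\dots,\alpha_j^n(y_j)$ by the Gram--Schmidt process, which changes them by $o(1)$, and we let $\iota_j$ send $e^p$ to the $p$-th resulting vector. Then $|Q_j\,\iota_j(\xi)|\to0$ for every $\xi\in\hol_b(B)$. This is the first assertion of Theorem A.

For the second one, pass to a subsequence along which Proposition \ref{prop:par} holds for each of the given sequences $(A_j)$. Then add to $\Phi_j$ the squares of the functions
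\[A_j(\alpha_j^{p_1},\dots,\alpha_j^{p_r})-A(e^{p_1},\dots,e^{p_r})(b)\]
and argue in the same way. \qed

\section{The limit measure on a closed Einstein manifold}\label{sec:meas}

The purpose of this section is to remove the assumption on the measures when the limit is a closed Einstein manifold.

\begin{prop}\label{prop:meas}
Let $X_j$ be closed connected manifolds with $\Ric\ge K_j\to K$, converging in the Gromov--Hausdorff sense to a closed Riemannian manifold $(B,g)$ with $\Ric(g)=Kg$. Then their normalized volume measures $m_j$ converge to the normalized volume measure of $B$.
\end{prop}

The main point is the next lemma. In bounded dimension it follows from the Bishop--Gromov inequality. In unbounded dimension that inequality gives nothing, and we use instead the absence of non-constant convex functions on $B$. We take the ambient space $\cX$ to be compact.

\begin{lemm}\label{lem:supp}
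Every weak limit of the $m_j$ has full support in $B$.
\end{lemm}

\begin{proof}
For $y\in B$ and $s>0$ put $F_j(y,s)=-\log m_j(B(y,s))$, the ball being taken in $\cX$. Fix $r>0$, small in terms of the geometry of $B$, and let $\Lambda_j=\sup_{y\in B}F_j(y,r)$. This is finite for $j$ large. It suffices to show that $\Lambda_j$ stays bounded.

Suppose that $\Lambda_j\to\infty$ along a subsequence. We may assume that $F_j(y,s)/\Lambda_j$ converges in $[0,\infty]$ for all rational $s$ and all $y$ in a countable dense set. By comparing nested balls we see that
\[I(y):=\sup_{s>0}\,\limsup_j\frac{F_j(y,s)}{\Lambda_j}=\sup_{s>0}\,\liminf_j\frac{F_j(y,s)}{\Lambda_j},\]
and that $I:B\to[0,\infty]$ is lower semicontinuous.

If $I>a$ on a compact set, then a finite covering shows that some neighborhood of this set in $\cX$ has $m_j$-measure $O(e^{-a'\Lambda_j})$ for some $a'>a$. We apply this to $B$ with $a=0$, and to closed balls of radius $r$ with $a=1$. We obtain:
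\begin{enumerate}
\item[(a)] $I$ vanishes somewhere;
\item[(b)] every closed ball of radius $r$ in $B$ meets the closed set $S=\{I\le1\}$.
\end{enumerate}
Choose $z_j\in B$ with $F_j(z_j,r)\ge\Lambda_j-1$, and let $z$ be a limit point of these. Then $B(z,r/2)\subset B(z_j,r)$ for infinitely many $j$, so that
\begin{enumerate}
\item[(c)] $I(z)\ge1$.
\end{enumerate}

Next we use the dimension-free Brunn--Minkowski inequality, which follows from \cite{CMS}. If $E_0,E_1\subset X_j$ are open, and if $E_t$ is the set of points at time $t$ of the minimizing geodesics from $E_0$ to $E_1$ parametrized by $[0,1]$, then
\[\log m_j(E_t)\ge(1-t)\log m_j(E_0)+t\log m_j(E_1)-k\operatorname{diam}(X_j)^2 .\]
Let $c:[0,1]\to B$ be a geodesic shorter than the injectivity radius $i_0$ of $B$, and let $s>0$. Take for $E_0,E_1$ the traces on $X_j$ of small enough balls centered at $c(0),c(1)$. Since $c$ is the only minimizing geodesic between its endpoints, we have $E_t\subset B(c(t),s)$ for $j$ large. Dividing by $\Lambda_j$, we get
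\[I(c(t))\le(1-t)I(c(0))+tI(c(1)),\qquad0<t<1.\]
In particular, $S$ contains every such geodesic whose endpoints lie in $S$.

We claim that $S=B$. Otherwise let $y\notin S$ and let $p$ be a nearest point of $S$. Then $d(p,y)\le r$ by (b). Prolong the geodesic from $p$ through $y$ up to length $i_0/2$, and choose $q\in S$ within distance $r$ of its endpoint. As $r$ is small, the geodesics from $p$ to $y$ and from $p$ to $q$ make an acute angle. The second one lies in $S$, and by the first variation formula it contains points closer to $y$ than $p$. This contradiction proves the claim.

Thus $I$ is bounded, and it is convex along every complete geodesic of $B$. So it is constant, which contradicts (a) and (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meas}]
Let $m$ be a weak limit of the $m_j$. By the stability of the curvature-dimension condition (see \cite{GMS}), $(B,d_g,m)$ is a $\mathrm{CD}(K',\infty)$ space for every $K'<K$.

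A theorem of Han \cite{Ha} states that a fully supported measure satisfying such a condition on a complete Riemannian manifold is of the form $e^{-V}\vol_g$, with $V$ locally Lipschitz. It applies to $m$ by Lemma \ref{lem:supp}. For a positive Lipschitz density, the condition $\mathrm{CD}(K',\infty)$ implies $\Ric(g)+\Hess V\ge K'g$ in the sense of distributions \cite[Theorem 6.11]{MR}. Letting $K'\to K$ we find $\Hess V\ge0$. Thus $V$ is subharmonic on a closed connected manifold, hence constant.
\end{proof}

\section{Limits of K\"ahler manifolds}

We prove Theorem B.

\medskip\noindent$(i)$ Let $J_j$ be the complex structure of $X_j$. By Theorem A we may assume that $\iota_j^*J_j\iota_j\to P(b)$, where $P$ is a parallel skew-symmetric endomorphism of $TB$ and $\iota_j^*$ is the adjoint of $\iota_j$.

Let $\xi\in\hol_b(B)$, and put $\hat\xi_j=\iota_j\xi\iota_j^*$. The algebra $\hol_{y_j}(X_j)$ commutes with $J_j$, so Theorem A gives
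\[J_j\hat\xi_j-\hat\xi_jJ_j\to0,\qquad\hat\xi_j+J_j\hat\xi_jJ_j\to0.\]
Composing with $\iota_j^*$ on the left and with $\iota_j$ on the right, we get in the limit
\[P\xi=\xi P,\qquad\xi+P\xi P=0.\]
Hence $P$ preserves the image of $\xi$, and $(1+P^2)\xi=0$. It follows that $P$ preserves $N$ and that $P^2=-1$ on $N$. So $P|_N$ is a parallel orthogonal complex structure.

In the hyperk\"ahler case, let $P_1,P_2,P_3$ be the limits of the three complex structures. The same argument shows that $a_1P_1+a_2P_2+a_3P_3$ has square $-1$ on $N$ for every unit vector $a\in\R^3$. Thus $P_1$ and $P_2$ anticommute on $N$, and $(P_1,P_2,P_1P_2)$ is a parallel hyperk\"ahler structure on this bundle.

\medskip\noindent$(ii)$ If $B$ is such a limit, then by Proposition \ref{prop:meas} the whole of $B$ is an Einstein region with $f$ constant, and $(i)$ applies.

Conversely, assume that $N$ has a parallel orthogonal complex structure. If $K\ne0$, then $B$ is K\"ahler and we take the constant sequence. Let $K=0$. By the Cheeger--Gromoll theorem (see \cite{Be}), the universal cover of $B$ is a product $Y\times\R^l$ with $Y$ compact, and $N$ lifts to $TY$. The group $\pi_1(B)$ preserves the product and acts on $\R^l$ through a crystallographic group. Let $L$ be its lattice of translations. We let $\pi_1(B)$ act on the torus $\R^l/\ep L$ through the linear part of this action, and we set
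\[X_\ep=\big(Y\times\R^l\times\R^l/\ep L\big)/\pi_1(B).\]
The complex structure of $Y$ and the standard complex structure of $\R^l\oplus\R^l$ are both invariant. So $X_\ep$ is a compact Ricci-flat K\"ahler manifold. The projection $X_\ep\to B$ is a Riemannian submersion whose fibers have diameter $O(\ep)$. Hence $X_\ep$ converges to $B$ as $\ep\to0$. \qed

\section{Generic holonomy}\label{sec:gen}

\subsection{A gap lemma}
We normalize the norm of $\Lambda^2V$ so that $|u\wedge v|=1$ for orthonormal vectors $u,v$.

\begin{lemm}\label{lem:gap}
There is a universal constant $\ep_0>0$ with the following property. Let $V$ be a Euclidean space, let $\h\subset\so(V)$ be a Lie subalgebra, and let $e_1,e_2,e_3\in V$ be orthonormal. If $e_1\wedge e_2$ and $e_1\wedge e_3$ are at distance at most $\ep_0$ from $\h$, then $\h$ has a generic factor.
\end{lemm}

\begin{proof}
In this proof, ``small'' and ``close'' refer to bounds which tend to zero with $\ep_0$ and do not depend on $V$ or $\h$. Let $\xi,\eta\in\h$ be within $\ep_0$ of $e_1\wedge e_2$ and $e_1\wedge e_3$ respectively.

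Both the norm and the operator norm of $\xi$ are close to $1$. Its normal form is therefore $\xi=\lambda\,u\wedge v+\xi'$, where $u,v$ is an orthonormal basis of a plane $L$, the number $\lambda$ is close to $1$, and $\xi'\in\so(L^\perp)$ is small. In particular $u\wedge v$ is close to $e_1\wedge e_2$.

The operator $D=\operatorname{ad}(u\wedge v)$ vanishes on $\so(L)\oplus\so(L^\perp)$ and has square $-1$ on $L\wedge L^\perp$. It commutes with $\operatorname{ad}\xi$, and the difference of these two skew-adjoint operators has small operator norm. Hence, on each eigenspace of $\operatorname{ad}\xi$, the operator $D$ acts by the element of $\{0,\pm\sqrt{-1}\}$ nearest to the eigenvalue. So $D$ is a real polynomial in $\operatorname{ad}\xi$, and it preserves $\h$.

The element $\eta_1=-D^2\eta$ lies in $\h\cap(L\wedge L^\perp)$ and is close to $e_1\wedge e_3$. After changing the orthonormal basis of $L$, the singular value decomposition gives
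\[\eta_1=a\,u\wedge e+a'\,v\wedge e',\qquad a\ge a'\ge0,\]
with $e,e'\in L^\perp$ orthonormal (the second term being absent if $a'=0$). Here $a$ is close to $1$ and $a'$ is small, so $a>a'$. The algebra $\h$ also contains
\[\eta_2=\pm D\eta_1=a\,v\wedge e-a'\,u\wedge e'.\]

If $a'=0$, then $\eta_1$ and $\eta_2$ generate the algebra $\so(3)$ of the span of $u,v,e$. If $a'>0$, write $\eta_i=sI_i+tI'_i$ for $i=1,2$, where $s=(a+a')/2$, $t=(a-a')/2$ and
\begin{align*}
I_1&=u\wedge e+v\wedge e',& I_2&=v\wedge e-u\wedge e',\\
I_1'&=u\wedge e-v\wedge e',& I_2'&=v\wedge e+u\wedge e'.
\end{align*}
On the span of $u,v,e,e'$, the elements $I_1,I_2$ are anticommuting complex structures which generate one simple ideal of $\so(4)$. The elements $I_1',I_2'$ do the same for the other ideal. Therefore
\[[\eta_1,[\eta_1,\eta_2]]=-4\,(s^3I_2+t^3I_2').\]
As $s>t>0$, both $I_2$ and $I_2'$ belong to $\h$. By symmetry so do $I_1$ and $I_1'$, and $\h$ contains this $\so(4)$.

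In both cases there is a subspace $W$ with $\dim W\ge3$ and $\so(W)\subset\h$. Choose it maximal. The orthogonal complement of $\so(W)$ in $\h$ is an $\so(W)$-submodule of $(W\wedge W^\perp)\oplus\so(W^\perp)$. The module $W$ is non-trivial and absolutely irreducible, while $\so(W^\perp)$ is a trivial module. So this complement has the form $(W\wedge W')\oplus\h'$, with $W'\subset W^\perp$ and $\h'\subset\so(W^\perp)$. A non-zero vector $w\in W'$ would give $\so(W\oplus\R w)\subset\h$, contradicting the maximality of $W$. Thus $W'=0$, and $W$ is $\h$-invariant.
\end{proof}

\subsection{Proof of Theorem C}
$(i)$ If $B$ has a generic factor, then $\hol_b(B)$ contains $e_1\wedge e_2$ and $e_1\wedge e_3$ for some orthonormal vectors $e_1,e_2,e_3$. By Theorem A, for $j$ large Lemma \ref{lem:gap} applies to $\hol_{y_j}(X_j)$ and the vectors $\iota_j(e_p)$. This proves the first assertion. The second one follows from Berger's classification, because locally symmetric Ricci-flat manifolds are flat, and because the algebras $\mathfrak u(p)$ and $\mathfrak{sp}(p)\oplus\mathfrak{sp}(1)$, $p\ge2$, as well as $\so(2)$, do not occur for Ricci-flat metrics; see \cite[Chapter 10]{Be}.

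\medskip\noindent$(ii)$ Otherwise there is a sequence of closed manifolds without generic factor, with $\Ric\ge K-1/j$, which converges to $B$. By Proposition \ref{prop:meas}, $B$ is an Einstein region of the limit. This contradicts $(i)$.

\medskip\noindent$(iii)$ For small $\mu\ge0$ consider the Riemannian Schwarzschild--de Sitter metric
\[g_\mu=\frac{dr^2}{U}+U\,d\tau^2+r^2g_{S^{n-2}},\qquad U(r)=1-r^{3-n}-\mu r^2.\]
We take $r\in[r_\mu,2]$, where $r_\mu$ is the zero of $U$ close to $1$, and $\tau$ of period $4\pi/U'(r_\mu)$. This is a smooth metric on $D^2\times S^{n-2}$ with $\Ric(g_\mu)=(n-1)\mu\, g_\mu$. Its boundary is strictly convex, since $U'(2)>0$. The eigenvalues of its curvature operator are
\[-\frac{U''}{2},\qquad-\frac{U'}{2r},\qquad\frac{1-U}{r^2}.\]
None of them vanishes when $\mu=0$. So every connected open subset of the Ricci-flat metric $g_0$ has holonomy algebra $\so(n)$.

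By Perelman's gluing theorem \cite{Pe}, \cite[Theorem 2]{BWW}, the double of a compact manifold with positive Ricci curvature and strictly convex boundary has a smooth metric of positive Ricci curvature, which agrees with the original one outside an arbitrarily small neighborhood of the boundary. For $\mu>0$ we thus get a metric $h_\mu$ of positive Ricci curvature on $S^2\times S^{n-2}$, equal to $g_\mu$ on $\{r<3/2\}$.

Choose base points on $\{r=5/4\}$. By Gromov's compactness theorem and the Bishop--Gromov inequality, there is a sequence $\mu_i\to0$ along which these manifolds, with their volume measures, converge to a proper pointed space $Z$ whose measure has full support. An open subset of $Z$ is a small ball of the metric $g_0$, with its volume measure.

Suppose that every $h_{\mu_i}$ were a limit as in the statement. After rescaling the measures by constants, a diagonal argument would exhibit $Z$ as a limit of manifolds without generic factor satisfying $\Ric\ge K_j\to0$. The ball above would then be an Einstein region with a generic factor, contradicting $(i)$. So one of the metrics $h_{\mu_i}$ has the required property. \qed

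\section{Further comments}

The results above have a definite limitation: they concern the part of the limit where the lower Ricci bound is attained. Collapsed limits of Calabi--Yau metrics often have non-zero Ricci curvature, produced by the variation of the fibers \cite{GW}, \cite{To}. Theorem A says nothing about such regions. It would be interesting to know which constraints on the curvature remain when the tensor $\Ric+\Hess f-Kg$ is not zero. Theorem C~$(iii)$ shows that there are some.

We also leave open the existence of a closed Ricci-flat manifold of generic holonomy. Theorem C~$(ii)$ shows that such a manifold would lie at positive Gromov--Hausdorff distance from all the known examples, in all dimensions at once. In the other direction, if one of the metrics of Theorem C~$(iii)$, with its volume measure, is a limit of closed Ricci-flat manifolds, then closed Ricci-flat manifolds with a generic factor do exist.

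\begin{thebibliography}{AKWW}

\bibitem[AH]{AH} L.~Ambrosio, S.~Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in: Measure theory in non-smooth spaces, De Gruyter, 2017; arXiv:1605.07908.

\bibitem[AKWW]{AKWW} B.~Ammann, K.~Kr\"oncke, H.~Weiss, F.~Witt, \emph{Holonomy rigidity for Ricci-flat metrics}, Math. Z. \textbf{291} (2019).

\bibitem[BGL]{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[Be]{Be} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BWW]{BWW} B.~Botvinnik, M.~Walsh, D.~Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. \textbf{23} (2019); arXiv:1712.05937.

\bibitem[CGP]{CGP} F.~Campana, H.~Guenancia, M.~P\u aun, \emph{Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

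\bibitem[CDS]{CDS} X.~Chen, S.~Donaldson, S.~Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds. I: Approximation of metrics with cone singularities}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Ch]{Ch} S.-S.~Chern, \emph{On a generalization of K\"ahler geometry}, in: Algebraic geometry and topology, Princeton Univ. Press, 1957.

\bibitem[CMS]{CMS} D.~Cordero-Erausquin, R.~McCann, M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001).

\bibitem[DWW]{DWW} X.~Dai, X.~Wang, G.~Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. \textbf{161} (2005).

\bibitem[FHN]{FHN} L.~Foscolo, M.~Haskins, J.~Nordstr\"om, \emph{Complete noncompact $G_2$-manifolds from asymptotically conical Calabi--Yau 3-folds}, Duke Math. J. \textbf{170} (2021).

\bibitem[Gi]{Gi} N.~Gigli, \emph{Riemann curvature tensor on RCD spaces and possible applications}, C. R. Math. Acad. Sci. Paris \textbf{357} (2019).

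\bibitem[GMS]{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. \textbf{111} (2015); arXiv:1311.4907.

\bibitem[Go]{Go} L.~G\"otzfried, \emph{Monotonicity of holonomy groups}, arXiv:2510.17340.

\bibitem[GW]{GW} M.~Gross, P.~M.~H.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

\bibitem[Ha]{Ha} B.-X.~Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. \textbf{373} (2020); arXiv:1902.00942.

\bibitem[Ho1]{Ho1} S.~Honda, \emph{Ricci curvature and $L^p$-convergence}, J. Reine Angew. Math. \textbf{705} (2015); arXiv:1212.2052.

\bibitem[Ho2]{Ho2} S.~Honda, \emph{Spectral convergence under bounded Ricci curvature}, J. Funct. Anal. \textbf{273} (2017); arXiv:1510.05349.

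\bibitem[Ho3]{Ho3} S.~Honda, \emph{Elliptic PDEs on compact Ricci limit spaces and applications}, Mem. Amer. Math. Soc. \textbf{253} (2018); arXiv:1410.3296.

\bibitem[MR]{MR} A.~Mondino, V.~Ryborz, \emph{On the equivalence of distributional and synthetic Ricci curvature lower bounds}, arXiv:2402.06486.

\bibitem[Pe]{Pe} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison geometry, MSRI Publ. \textbf{30}, 1997.

\bibitem[To]{To} V.~Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. \textbf{84} (2010).

\end{thebibliography}

\end{document}
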